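\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Definition}{Definition}
\newtheorem{Example}{Example}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lie}{\mathfrak{l}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\newenvironment{pf}[1][Proof]{\noindent\textit{#1:}\ \ }{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
{\Large A modularity threshold for towers\\ attaining Lewittes' bound}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\begin{minipage}{12cm}
{\small \textbf{Abstract:} Consider a tower of Artin--Schreier extensions of $\Fq(y)$ in which only the pole of $y$ ramifies and all other rational places split. Every field in such a tower attains Lewittes' bound. For square $q$ we show that the nature of these towers changes at two thirds of the Drinfeld--Vl\u{a}du\c{t} bound. In characteristic at least $5$, a tower with limit greater than $\frac23\sqrt q$ is Drinfeld modular up to a finite extension, and an optimal tower is Drinfeld modular. On the other hand, we construct a Galois tower with limit at least $\frac23(\sqrt q-1)$ in which every Frobenius element has finite order. Its Galois group has no infinite linear image. The construction works over every non-prime field except $\mathbb{F}_4$.

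\medskip
\noindent\textbf{MSC-class:} 11G20; 14G15 (primary); 11G09; 11S15; 20E18}
\end{minipage}
\end{center}

\section{Introduction}

Let $F$ be a function field of one variable with full constant field $\Fq$. We write $N(F)$ for its number of rational places and $g(F)$ for its genus. The limit of a tower $F^{(1)}\subset F^{(2)}\subset\cdots$ is $\kappa=\lim N(F^{(i)})/g(F^{(i)})$. Drinfeld and Vl\u{a}du\c{t}~\cite{DV} proved that $\kappa\le\sqrt q-1$, and towers attaining this value are called optimal. Lewittes~\cite{Lew} proved that $N(F)\le q\lambda_1+1$, where $\lambda_1$ is the multiplicity of the Weierstrass semigroup of any rational place. Geil and Matsumoto~\cite{GM} refined his bound and used it to restrict the semigroups that occur in good towers. In particular they showed that $\liminf\lambda_1/g\ge\kappa/q$.

Behind such restrictions lies the question of what a tower with a large limit has to look like. For square $q$, modular curves give optimal towers~\cite{Ih81,TVZ}. The explicit towers of Garcia and Stichtenoth~\cite{GS} turned out to be modular too~\cite{El2}, and the towers of~\cite{BBGS} over non-prime fields come from Drinfeld modules of higher rank. Class field towers are far more flexible, but they have given limits only of order $\log q$ in general and $q^{1/4}$ for squares~\cite{NX}. Elkies~\cite{El1} suggested that all optimal recursive towers are modular; see also~\cite[Sec.~1]{E6} and the survey~\cite{Be}. Two questions arise. Does a large limit force modularity? And can a tower with no modular part have a limit of order $\sqrt q$ at all?

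We answer both questions for Artin--Schreier towers that have one ramified place and attain Lewittes' bound. Let $q$ be a square, of characteristic at least $5$. We prove that such a tower with $\kappa>\frac23\sqrt q$ lies in a finite extension of one specific Drinfeld modular tower. We also construct such a tower with $\kappa\ge\frac23(\sqrt q-1)$ that has no modular part. So the constant $\frac23$ is sharp in both statements. As far as we know, this is the first construction of towers with limit of order $\sqrt q$ that are not modular or built on a modular tower. The closest earlier rigidity result we know is Ihara's theorem~\cite{Ih75} that the modular curve of level $n$ over $\mathbb{F}_{p^2}$ has no unramified cover in which the supersingular points split. Here we allow a fixed proportion of additional ramification.

Section~\ref{sec:thr} states the theorems and reduces the rigidity statement to one about ramification breaks. Section~\ref{sec:frob} computes breaks from Frobenius equations. Section~\ref{sec:ex} applies this to construct the towers, and Section~\ref{sec:small} classifies the extensions with small breaks. Section~\ref{sec:con} says what remains open.

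\section{The threshold}\label{sec:thr}

Throughout, $q=p^f$ and $r=p^{\lceil f/2\rceil}$. Thus $r=\sqrt q$ when $q$ is a square.

\begin{Definition}
An extremal tower is a tower $\Fq(y)=F^{(1)}\subset F^{(2)}\subset\cdots$ whose steps are Galois of degree $p$, in which only places above the pole of $y$ ramify, and in which the other $q$ rational places of $\Fq(y)$ split completely.
\end{Definition}

Put $x=y^q-y$. We call a Galois extension $K/\Fq(x)$ \emph{admissible} if its group $G$ is pro-$p$, it is unramified outside the pole of $x$, and the zero of $x$ splits completely. The splitting forces the constant field to be $\Fq$. The pole of $x$ is totally ramified, since a proper inertia group would lie in a normal subgroup of index $p$ and so give an unramified geometric extension of $\Fq(x)$.

The Galois closure of an extremal tower over $\Fq(x)$ is admissible. Conversely, an infinite admissible extension containing $y$ is the union of an extremal tower. For a member $F$ of an extremal tower we have
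$$N(F)=q\,[F:\Fq(y)]+1=[F:\Fq(x)]+1 .$$
The function $y$ has a single pole in $F$, of order $[F:\Fq(y)]$. So Lewittes' bound at this place is an equality, and the inequality $\liminf\lambda_1/g\ge\kappa/q$ of~\cite{GM} is an equality as well.

Let $q=r^2$, let $\Omega$ be a separable closure of $\Fq(x)$, and let $\tau$ act on $\Omega[[z]]$ by raising coefficients to the power $r$. The equation
\begin{equation}\label{eq:mod}
wY^\tau w=\begin{pmatrix}1&xz\\0&1\end{pmatrix}Y,\qquad w=\begin{pmatrix}0&1\\1&0\end{pmatrix},
\end{equation}
can be solved one power of $z$ at a time. We take a solution $Y\equiv1 \bmod z$ whose diagonal entries are even in $z$ and whose other entries are odd. Let $M$ be the field generated over $\Fq(x)$ by its coefficients. The coefficient of $z$ in $Y_{12}$ is a root of $y^q-y=x$, so $y\in M$.

\begin{Remark}\rm
The field $M$ is Drinfeld modular. The Drinfeld $\mathbb{F}_r[T]$-module $\phi_T=\tau^2-x\tau$ has $j$-invariant $x^{r+1}$. With $T=z^{-2}$, the operator $\tau$ acts on the basis $1,z\tau$ of its motive by $z^{-1}w\left(\begin{smallmatrix}1&xz\\0&1\end{smallmatrix}\right)$. So (\ref{eq:mod}) says that $Y$ identifies this motive, at $T=\infty$, with that of the supersingular module $\tau^2$. This is a level structure at infinity as in~\cite{Dr,Yu}.
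\end{Remark}

Our two main results follow.

\begin{Theorem}\label{th:rigid}
Let $p\ge5$ and $q=r^2$. Let $L$ be the union of an extremal tower with limit $\kappa$.
\begin{enumerate}
\item[(a)] If $\kappa>\frac23r$, then $L$ is a finite extension of $L\cap M$.
\item[(b)] If $\kappa\ge\frac{2p}{3p-1}\,r$, then $L\subseteq M$ and $\kappa=r-1$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{th:wild}
Let $q\ne4$ be a prime power that is not a prime. There is an extremal tower with limit
$$\kappa\ge\frac23\cdot\frac{q-1}{r+1}$$
whose union $L$ is Galois over $\Fq(x)$ and has the following properties.
\begin{enumerate}
\item[(a)] Every place of $\Fq(x)$ has finite residue degree in $L$.
\item[(b)] Every continuous finite-dimensional representation, over a local field, of an open subgroup of $\Gal(L/\Fq(x))$ has finite image.
\item[(c)] If $q$ is a square, then $\kappa\ge\frac23(r-1)$ and $L\cap M$ is finite over $\Fq(x)$.
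\end{enumerate}
\end{Theorem}

For an admissible $K$ with group $G$, let $G^u$ be the upper ramification groups at the pole of $x$. We call $u(K)=\sup\{u\mid G^u\ne1\}$ the \emph{break} of $K$. A bound $u(K)\le1+\eps$ passes to Galois subextensions and to composita. Let $F\subseteq K$ have finite degree $n$ over $\Fq(x)$, and let $F^{[u]}$ be the subfield of $F$ fixed by $G^u$. The conductor--discriminant formula~\cite[Ch.~VI]{Se} and the Hurwitz formula give
\begin{equation}\label{eq:genus}
\frac{2g(F)-2}{n}=-2+\int_{-1}^{\infty}\Big(1-\frac1{[F:F^{[u]}]}\Big)\,du .
\end{equation}
In particular,
\begin{equation}\label{eq:lim}
\text{if } u(K)\le1+\eps, \text{ then every extremal tower in $K$ has } \kappa\ge2/\eps .
\end{equation}
We show in Example~\ref{ex:mod} that $M$ is infinite and admissible, with $u(M)\le1+\eps_0$, where $\eps_0=2/(r-1)$. Theorem~\ref{th:rigid} rests on the following converse, proved in Section~\ref{sec:small}.

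\begin{Theorem}\label{th:break}
Let $p\ge5$ and let $K$ be admissible.
\begin{enumerate}
\item[(a)] If $f$ is even and $u(K)<1+3/r$, then $K\subseteq M$.
\item[(b)] If $f$ is odd and $u(K)<1+r/q$, then $K\subseteq\Fq(y)$.
\end{enumerate}
\end{Theorem}

\begin{pf}[Proof of Theorem~\ref{th:rigid}]
Put $m_i=[F^{(i)}:F^{(i)}\cap M]=[F^{(i)}M:M]$. These are powers of $p$, and they increase to $m=[L:L\cap M]\le\infty$. By Theorem~\ref{th:break} we have $(F^{(i)})^{[u]}\subseteq M$ for $u<1+3/r$. So for these $u$ the integrand in (\ref{eq:genus}) is at least $1-1/m_i$. If $m=\infty$ this gives $2/\kappa\ge3/r$, which proves (a).

In the situation of (b), $m$ is therefore finite, and the fields $F^{(i)}\cap M$ have unbounded degree. For $u\le1+\eps_0$ the integrand for $F^{(i)}$ is at least the integrand for $F^{(i)}\cap M$, and for larger $u$ the latter vanishes. The Drinfeld--Vl\u{a}du\c{t} bound for the fields $F^{(i)}\cap M$ now gives
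$$\frac2\kappa\ge\eps_0+\Big(1-\frac1m\Big)\Big(\frac3r-\eps_0\Big).$$
If $m\ge p$, the right side exceeds $(3p-1)/(pr)$, contrary to the hypothesis. Hence $m=1$, and $\kappa=r-1$ follows from (\ref{eq:lim}).
\end{pf}

\begin{Corollary}
Let $p\ge5$ and $q=p^{2m+1}$ with $m\ge1$. Every extremal tower has $\kappa\le2p^m$. So the tower of Theorem~\ref{th:wild} has the largest possible order of magnitude among extremal towers.
\end{Corollary}

\begin{pf}
By Theorem~\ref{th:break}(b), the integrand in (\ref{eq:genus}) is at least $1-q/n$ for $u<1+p^{-m}$.
\end{pf}

\section{Frobenius equations}\label{sec:frob}

Let $R=\Fq\oplus J$ be a finite-dimensional $\Fq$-algebra, with $J$ a nilpotent ideal. Let $\sigma$ act on $R\otimes\Omega$ through the $q$-th power map of $\Omega$. For $A\in1+xJ[x]$ consider the equation
\begin{equation}\label{eq:frob}
Y^\sigma=A(x)\,Y,\qquad Y\in1+J\otimes\Omega .
\end{equation}
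It implies $Y^{\sigma^d}=\Pi_d(x)Y$, where $\Pi_d(x)=A(x^{q^{d-1}})\cdots A(x^q)A(x)$.

\begin{Lemma}\label{le:frob}
Equation (\ref{eq:frob}) has a solution. Its coordinates generate a finite admissible extension $K_A$, independent of the solution. The rule $\gamma(Y)=Y\rho(\gamma)$ defines an embedding $\rho:\Gal(K_A/\Fq(x))\to1+J$. If $\xi\in\overline{\mathbb{F}}_q$ has degree $d$ and $\gamma$ is a Frobenius element at $x=\xi$, then $\rho(\gamma)$ is conjugate to $\Pi_d(\xi)$ in $1+J\otimes\overline{\mathbb{F}}_q$.
\end{Lemma}

\begin{pf}
Solve modulo $J^2,J^3,\ldots$ in turn. Each new coordinate satisfies an equation $v^q-v=h$, where $h$ is a polynomial in $x$ and the earlier coordinates. So the coordinates are integral over $\Fq[x]$, and $K_A$ is unramified outside the pole of $x$. Two solutions differ by a right factor in $1+J$, which gives $\rho$. Reduction at a place above $\xi$ gives $\overline Y\rho(\gamma)=\Pi_d(\xi)\overline Y$. For $\xi=0$ this shows $\gamma=1$.
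\end{pf}

Let $K\ne\Fq(x)$ be finite and admissible. By Hensel's lemma there is a unique $\Fq$-algebra homomorphism
$$\theta:K\to K[[\delta]],\qquad\theta(v)=\sum_jv_j\delta^j,$$
with $v_0=v$ and $\theta(x)=x+\delta$. Let $\deg$ be minus the valuation at the pole of $x$, normalized by $\deg x=1$. Extend it to a complete algebraically closed field containing $K$, and let $\Delta_\eps$ be the disc $\deg\delta<-\eps$ in that field. The next lemma is a form of the known description of breaks by the splitting of discs; compare~\cite{AS}.

\begin{Lemma}\label{le:disc}
Let $\eps\ge0$. If $u(K)\le1+\eps$, then $\theta(v)$ converges on $\Delta_\eps$ for all $v\in K$. Conversely, if $\theta(v)$ converges on $\Delta_\eps$ for a set of generators $v$ of $K/\Fq(x)$, then $u(K)\le1+\eps$.
\end{Lemma}

\begin{pf}
Put $u=u(K)$. Let $t\in K$ be a uniformizer at the pole of $x$, and write $1/x=\pi(t)$ with $\pi$ a power series over $\Fq$. By Weierstrass preparation,
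$$\psi(\eta):=\pi(t+\eta)-\pi(t)=(\text{unit})\cdot\prod_{\gamma\in G}\big(\eta-(\gamma t-t)\big).$$
Let $d=\min_{\gamma\ne1}\deg(\gamma t-t)$. Then $\psi$ maps the disc $\deg\eta<d$ isomorphically onto the disc of elements of degree less than
$$d+\sum_{\gamma\ne1}\deg(\gamma t-t)=-1-u ,$$
where the equality is \cite[Ch.~IV, \S3, Lem.~3]{Se}. The map $\delta\mapsto1/(x+\delta)-1/x$ takes $\Delta_{u-1}$ isomorphically onto the same disc. The series $\eta(\delta)=\theta(t)-t$ satisfies
\begin{equation}\label{eq:eta}
\psi(\eta(\delta))=\frac1{x+\delta}-\frac1x .
\end{equation}
So it converges on $\Delta_{u-1}$, with $\deg\eta<d<\deg t$. Expanding $v$ as a Laurent series in $t$ proves the first claim.

For the converse let $\eps'>\eps$. On the ring generated over $\Fq[x]$ by the given generators put $W(v)=\max_j(\deg v_j-\eps'j)$. By Gauss' lemma $-W$ is a valuation, and $W(x)=1$. Only one place of $K$ lies above the pole of $x$, so $W=\deg$. This holds for every $\eps'>\eps$. Hence for $v\neq0$ in this ring, $\theta(v)/v-1$ converges on $\Delta_\eps$ and has negative degree there. This property passes to quotients, and so it holds for $v=t$.

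Thus (\ref{eq:eta}) holds on $\Delta_\eps$, and its right side is injective. So $\psi$ is injective on $\eta(\Delta_\eps)$, which is a disc around $0$. This disc contains no $\gamma t-t$ with $\gamma\ne1$, and hence lies in $\deg\eta<d$. Therefore $\Delta_\eps\subseteq\Delta_{u-1}$.
\end{pf}

For a solution of (\ref{eq:frob}) put $\Theta=\theta(Y)Y^{-1}=\sum_j\Theta_j\delta^j$. Since $\theta(Y^{\sigma^d})\equiv Y^{\sigma^d}$ modulo $\delta^{q^d}$, we have
\begin{equation}\label{eq:taylor}
\Theta\equiv\Pi_d(x+\delta)^{-1}\Pi_d(x)\pmod{\delta^{q^d}} .
\end{equation}
In particular $\Theta_j\in R[x]$. We will use the following telescoping identity. If $P_j=B_{j-1}\cdots B_0$ with $B_i\in1+J[x]$, then
\begin{equation}\label{eq:tele}
\begin{gathered}
P_m(x+\delta)^{-1}P_m(x)=C_0C_1\cdots C_{m-1},\\
C_j=P_j(x)^{-1}B_j(x+\delta)^{-1}B_j(x)P_j(x).
\end{gathered}
\end{equation}

\begin{Proposition}\label{pr:upper}
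Let $a,b\in1+sJ[s]$ satisfy $a(s+s')=a(s)a(s')$ and $b(s+s')=b(s)b(s')$. Assume that for every $i\ge1$ the two alternating products $a(s_1)b(s_2)\cdots$ and $b(s_1)a(s_2)\cdots$ with $2i+1$ factors have total degree at most $ci+1$. Then $A(x)=b(x^r)a(x)$ satisfies
$$u(K_A)\le1+c\,\frac{r+1}{q-1}.$$
\end{Proposition}

\begin{pf}
Put $\eps=c(r+1)/(q-1)$. Let $(a_j,Q_j)$ be $(a,q^k)$ for $j=2k$ and $(b,rq^k)$ for $j=2k+1$. By (\ref{eq:taylor}) and (\ref{eq:tele}) we have $\Theta=C_0C_1\cdots$, where
$$C_j=a_0(-x^{Q_0})\cdots a_{j-1}(-x^{Q_{j-1}})\;a_j(-\delta^{Q_j})\;a_{j-1}(x^{Q_{j-1}})\cdots a_0(x^{Q_0}).$$
Expand this product. The terms free of $\delta$ add up to $1$. Consider a nonzero term involving $\delta$. Let $n_i$ be its total degree in the arguments of the $2i$ factors at distance $1,\ldots,i$ from the middle one. The hypothesis gives $n_i\le ci$. By partial summation, the degree of the term in $x$ is
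$$\sum_{i=1}^j(n_i-n_{i-1})Q_{j-i}\le c\sum_{i=1}^jQ_{j-i}\le c\,Q_j\,\frac{r/q+1/q}{1-1/q}=\eps Q_j .$$
Its degree in $\delta$ is at least $Q_j$. Hence $\deg\Theta_k\le\eps k$ for all $k$. So $\theta(Y)$ converges on $\Delta_\eps$, and Lemma~\ref{le:disc} applies.
\end{pf}

\section{Examples}\label{sec:ex}

We write $e_{ij}$ for the matrix units.

\begin{Example}\label{ex:mod}\rm
Let $q=r^2$, $a(s)=1+sze_{12}$ and $b(s)=1+sze_{21}$. Applying (\ref{eq:mod}) twice gives $Y^\sigma=b(x^r)a(x)Y$. Work modulo powers of $z$, in the algebra generated by $ze_{12}$ and $ze_{21}$. Lemma~\ref{le:frob} and Proposition~\ref{pr:upper} with $c=2$ show that $M$ is admissible and $u(M)\le1+2/(r-1)$.

We determine its Galois group. The matrices
$$\begin{pmatrix}\alpha&\beta\\ \beta^\tau&\alpha^\tau\end{pmatrix},\qquad\alpha\in\Fq((z^2)),\quad\beta\in z\Fq((z^2)),$$
form the quaternion division algebra $D$ over $\mathbb{F}_r((z^2))$. Let $P\subset\SL_1(D)$ be the group of those of determinant $1$ that are congruent to $1$ modulo $z$. By (\ref{eq:mod}), $\det Y$ is fixed by $\tau$, and $w\rho(\gamma)^\tau w=\rho(\gamma)$. So $\rho$ takes values in $P$. If $\gamma y=y+\beta$ with $\beta\in\Fq$, then
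\begin{equation}\label{eq:first}
\rho(\gamma)\equiv1+z(\beta e_{12}+\beta^re_{21})\pmod{z^2}.
\end{equation}
Filter $P$ by powers of $z$. The odd layers are $\{\beta\in\Fq\}$ and the even layers are $\{\alpha\in\Fq\mid\alpha^r=-\alpha\}$. Commutators are given by $[\beta,\beta']=\beta\beta'^r-\beta^r\beta'$ and $[\alpha,\beta]=2\alpha\beta$.

Let $p$ be odd. Then the commutators of any nonzero element of a layer with the first layer fill the next layer. Hence $\Gal(M/\Fq(x))=P$, and every nontrivial closed normal subgroup of $P$ is open.

For every $p$ the Frobenius element at $x=1$ has trace $2+z^2$ and hence infinite order. So $M$ is infinite. By (\ref{eq:lim}), it gives towers attaining the bounds of Lewittes and of Drinfeld and Vl\u{a}du\c{t} at the same time.
\end{Example}

With $c=3$ there is room for two arbitrary non-commuting parameters.

\begin{Example}\label{ex:wild}\rm
Let $S$ be any $\Fq$-algebra and $z_1,z_2\in S$. In the ring of $5\times5$ matrices over $S$ put
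$$E=e_{12}+e_{34}+2e_{45},\qquad E'=e_{35},\qquad H=z_1e_{21}+z_2e_{23}+e_{51},$$
$$a(s)=1+sE+s^2E',\qquad b(s)=1+sH .$$
We have $E^2=2E'$ and $EE'=E'E=E'^2=H^2=0$. So $a$ and $b$ are homomorphisms in $s$.

View $e_{ij}$ as an arrow $i\to j$. In an alternating product each factor contributes degree at most $1$, unless it uses the arrow $3\to5$, which contributes $2$. The shortest way back is $5\to1\to2\to3$. So $2i+1$ factors use the arrow $3\to5$ at most $1+\lfloor i/2\rfloor\le i$ times. The degree hypothesis of Proposition~\ref{pr:upper} therefore holds with $c=3$.
\end{Example}

We now choose $S$ by Golod's method~\cite{Go}. In class field towers, Frobenius elements were given finite order in a similar way in~\cite{HMR}.

\medskip
\begin{pf}[Proof of Theorem~\ref{th:wild}]
Start with the free algebra $\Fq\langle z_1,z_2\rangle$ and $A=b(x^r)a(x)$ from Example~\ref{ex:wild}. Every path of five arrows uses an arrow leaving the vertex $2$. So the entries of a product of $5k$ of the matrices $E,E',H$ have only terms of degree at least $k$.

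For each $\xi\in\overline{\mathbb{F}}_q$, of degree $d_\xi$, choose $k_\xi\ge2$ in such a way that
$$\sum_\xi75\,d_\xi\,(2/3)^{k_\xi}<1/3 .$$
Split the entries of $(\Pi_{d_\xi}(\xi)-1)^{5k_\xi}$ into homogeneous parts, and split these into coordinates over $\Fq$. This gives at most $25d_\xi$ elements in each degree $n\ge k_\xi$. Let $S$ be the quotient of the free algebra by all these elements, for all $\xi$. If $\nu_n$ is the number of relations of degree $n$, then
$$1-2\cdot\tfrac23+\sum_n\nu_n(2/3)^n<0 .$$
By the Golod--Shafarevich theorem~\cite{GoSh}, this implies that the graded algebra $S$ has infinite dimension.

Let $R_n$ be the algebra generated by $E,E',H$ in the matrices over $S/S_{\ge n}$. The ideal $J_n$ generated by these three matrices is nilpotent. Let $K_n$ be the field $K_A$ for $R_n$, with group $G_n\subseteq1+J_n$, and put $L=\bigcup_nK_n$. Then $L$ is admissible, and $u(L)\le1+3(r+1)/(q-1)$ by Proposition~\ref{pr:upper}. For $n=1$ the $(1,2)$ entry of (\ref{eq:frob}) reads $Y_{12}^q=Y_{12}+x$, so $y\in L$.

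We show that $L$ is infinite. By Lemma~\ref{le:frob}, for each $\xi\in\Fq$ the group $G_n$ has an element congruent to $1+\xi E+\xi^2E'+\xi^rH$ modulo $J_n^2$. Our assumptions give $3\le r<q$, so the functions $\xi,\xi^2,\xi^r$ on $\Fq$ are linearly independent. Hence the elements $\gamma-1$ span $J_n/J_n^2$, and so $G_n$ spans $R_n$.

The second rows of $HE$ and $HE'HE$ are $(0,z_1,0,z_2,0)$ and $(0,z_2,0,0,0)$, and their fourth rows vanish. So every monomial in $z_1,z_2$ is the $(2,2)$ entry of a product of these two matrices. It follows that
$$\#G_n\ge\dim R_n\ge\dim S/S_{\ge n}\to\infty .$$
The bound on $\kappa$ now follows from (\ref{eq:lim}).

(a) The pole of $x$ is totally ramified. At $x=\xi$ the matrix $\Pi_{d_\xi}(\xi)$ has order dividing $p^e$ in every $R_n\otimes\overline{\mathbb{F}}_q$, as soon as $p^e\ge5k_\xi$. By Lemma~\ref{le:frob} the same holds for the Frobenius element.

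(b) As $u(L)$ is finite, $L$ contains only finitely many cyclic extensions of $\Fq(x)$ of degree $p$. So the Galois group and its open subgroups are topologically finitely generated. In an open subgroup the Frobenius elements are dense by Chebotarev's theorem, and they have finite $p$-power order by (a). Matrices of given size and finite order over a non-archimedean local field have bounded order. So the image of a representation has finite exponent. A finitely generated periodic linear group is finite~\cite[Ch.~4]{We}, and hence the image is finite. Over an archimedean field the image of any profinite group is finite.

(c) For $q=r^2$ we have $(q-1)/(r+1)=r-1$. If $p$ is odd, Example~\ref{ex:mod} shows that $L\cap M$ is finite over $\Fq(x)$ or equal to $M$, and (b) excludes the second case.

If $p=2$, we use that $D$ is a division algebra. Let $X=\Gal(M/\Fq(x))\subseteq\SL_1(D)$. By (\ref{eq:first}) it is non-abelian, and it is torsion-free because $1$ is the only unipotent element of $D$. So it neither lies in nor normalizes a torus, and it is Zariski dense. By (b), the closed normal subgroup $X_0=\Gal(M/L\cap M)$ is nontrivial, hence infinite and Zariski dense too. We use Pink's theorem~\cite[Th.~0.2]{Pi}: the closed commutator subgroup of a compact Zariski dense subgroup of an absolutely simple group over a local field is the image of an open subgroup of the simply connected cover of a model over a closed subfield. Apply it to $X$. A compact open subgroup of such a cover has only finite or open closed normal subgroups~\cite{Ri}. So $X_0\cap[X,X]$ is open in $[X,X]$. Since $X$ has a finite break, $X/[X,X]$ is finite by class field theory. Hence $X/X_0$ is finite.
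\end{pf}

\section{Extensions with small breaks}\label{sec:small}

In this section $p\ge5$. For a pro-$p$ group $G$, let $G_n$ now denote the closed lower central series, and let $\g=\bigoplus_nG_n/G_{n+1}$ be the graded Lie ring. A small break forces relations in $\g$. Relations of this shape occur in Abrashkin's description of ramification in nilpotency class less than $p$~\cite{Ab}. We derive what we need directly.

\begin{Proposition}\label{pr:rel}
Let $K$ be admissible with group $G$. Assume that $y\in K$ and $u(K)\le1+\eps$ with $\eps<1$. Then $G/G_2=\Gal(\Fq(y)/\Fq(x))$. Define a basis $E_i$, $i\in\mathbb{Z}/f$, of $\g_1\otimes_{\mathbb{F}_p}\Fq$ by requiring that $y\mapsto y+\beta$ has class $\sum_i\beta^{p^i}E_i$. Then
\begin{equation}\label{eq:rel}
(\ad E_{i-j})^kE_i=0\qquad\text{whenever } j\ge1,\ k\le3 \text{ and } k>\eps p^j .
\end{equation}
\end{Proposition}

\begin{pf}
We may assume that $G$ is finite. Let $R$ be the quotient of $\Fq[G]$ by the $(p+1)$-st power of the augmentation ideal, and let $J$ be the image of that ideal. Choose $v\in K$ integral over $\Fq[x]$ with trace $1$, and put $Y=\sum_\gamma\gamma^{-1}\otimes\gamma(v)$. Then $Y\in1+J\otimes K$ and $\gamma(Y)=Y\gamma$. So $A=Y^\sigma Y^{-1}$ lies in $1+J[x]$, and $A(0)=1$ because the zero of $x$ splits. We are free to replace $Y$ by $BY$ with $B\in1+xJ[x]$. For any such choice, Lemma~\ref{le:disc} gives
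\begin{equation}\label{eq:growth}
\limsup_{n\to\infty}\ p^{-n}\deg\Theta_{p^n}\le\eps .
\end{equation}

\emph{Step 1: a normal form.} For elements $Z_i\in J$, $i\in\mathbb{Z}/f$, put
$$e_i(s)=\sum_{k<p}\frac{s^kZ_i^k}{k!},\qquad A_0(x)=e_{f-1}(x^{p^{f-1}})\cdots e_1(x^p)\,e_0(x).$$
We claim that $Y$ and the $Z_i$ can be chosen so that $A=A_0$, and that then $Z_i^p=0$.

Assume $A\equiv A_0$ modulo $J^k$, where $1\le k\le p$, and work modulo $J^{k+1}$. Write $A=A_0+c$ with $c=\sum_{N\ge1}c_Nx^N$ and $c_N\in J^k$. Multiplying $Y$ by $1+c'x^N$ with $c'\in J^k$ adds $c'(x^{qN}-x^N)$ to $A$. So we may remove all exponents divisible by $q$. By changing the $Z_i$ we then remove the exponents that are powers of $p$.

Let $\Theta^0$ be the series (\ref{eq:taylor}) for $A_0$. Then
$$\Theta=\Theta^0-\sum_{l\ge0}\Big(c\big((x+\delta)^{q^l}\big)-c\big(x^{q^l}\big)\Big).$$
Expand $\Theta^0$ by (\ref{eq:tele}) with $B_j=e_j(x^{p^j})$. We have
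$$e_j(s+d)^{-1}e_j(s)=e_j(-d)+Z_j^p\,\chi(s,d),$$
where $\chi$ is homogeneous of degree $p$ and $\chi\equiv-s^{p-1}d$ modulo $d^2$.

Consider the coefficient of $\delta^{p^n}$ in $\Theta^0$. A term not coming from $\chi$ is a word of length at most $p$ in the $Z_j$. At most $p-1$ of its letters carry a power of $x$, and each such power is $x^{p^j}$ with $j<n$. So its degree in $x$ is less than $p^n$. The terms coming from $\chi$ are $-Z_n^px^{(p-1)p^n}$ and a constant.

Now let $c_N\ne0$, where $N=\nu p^i$ with $p\nmid\nu$ and $\nu\ge2$. For all large $n\equiv i\bmod f$, the coefficient of $x^{(\nu-1)p^n}$ in $\Theta_{p^n}$ is $-\nu c_N\ne0$. This contradicts (\ref{eq:growth}). So $c=0$, which completes the induction. For $k=p$ the term $-Z_n^px^{(p-1)p^n}$ must vanish for the same reason, and the claim follows.

\emph{Step 2: relations in $R$.} Work modulo $J^5$. Words now have at most $4<p$ letters, so no carries occur when their exponents are added in base $p$. Hence $\Theta_{p^n}=-P_n^{-1}Z_nP_n$. For $k\le3$ the coefficient of $x^{kp^{n-j}}$ in it is $-(-\ad Z_{n-j})^kZ_n/k!$. By (\ref{eq:growth}), the $Z_i$ satisfy the relations (\ref{eq:rel}) modulo $J^5$.

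Modulo $J^2$ we have $Y\equiv1+\sum_iy^{p^i}Z_i$ up to a constant. So $\gamma-1\equiv\sum_i\beta^{p^i}Z_i$ if $\gamma y=y+\beta$. Thus the $Z_i$ span $J/J^2$, and the Frattini quotient of $G$ is $\Gal(\Fq(y)/\Fq(x))$.

\emph{Step 3: relations in $\g$.} The dimension subgroups of $G$ are $D_n=\prod_{ip^j\ge n}G_i^{p^j}$. The restricted Lie algebra $\bigoplus_nD_n/D_{n+1}$ embeds in the graded ring of $\mathbb{F}_p[G]$; see~\cite[Chs.~11, 12]{DDMS}. By Jacobson's formula and $Z_i^p=0$, the $p$-th power of any linear combination of the $Z_i$ is a Lie polynomial of degree $p$ in them. Hence $G^p\subseteq G_pD_{p+1}$.

For $Q=G/G_p$ this says $Q^p\subseteq[Q,Q]^pQ^{p^2}$. The group $Q$ has class less than $p$, so it is regular, and $[Q,Q]^p=[Q^p,Q]$ by~\cite[III.10]{Hu}. Therefore $Q^p=1$. It follows that $D_n=G_n$ for $n\le p$. In particular $\g_1$, and hence $\g$, is killed by $p$. The relations of Step~2 have degree at most $4<p$, so they hold in $\g\otimes\Fq$, with $E_i$ the class of $Z_i$.
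\end{pf}

For $q=r^2$ and $\eps<3/r$, the relations (\ref{eq:rel}) include the Serre relations of the affine Lie algebra of $\mathfrak{sl}_2$. We need their consequences in characteristic $p$. Computations of this kind are familiar from the theory of thin Lie algebras~\cite{CMNS}.

\begin{Lemma}\label{le:lie}
Let $\lie$ be a Lie algebra in characteristic $p\ge5$, generated by $U$ and $V$ with $(\ad U)^3V=(\ad V)^3U=0$. Put $\partial=\frac12\ad[U,V]$, $U_k=\partial^kU$, $V_k=(-\partial)^kV$ and $h_{ij}=[U_i,V_j]$. Then $\lie$ is spanned by the $U_k$, the $V_k$ and the $h_{ij}$.
\end{Lemma}

\begin{pf}
It suffices to prove the following for all $n$:
\begin{itemize}
\item[$(a_n)$] $[U_i,U_j]=[V_i,V_j]=0$ for $i+j=n$;
\item[$(b_n)$] $[h_{ij},U_k]=2U_{n+1}$ and $[h_{ij},V_k]=-2V_{n+1}$ for $i+j+k=n$.
\end{itemize}
By symmetry we treat only the assertions about $U$. The statements $(a_0)$ and $(b_0)$ are trivial, and $(a_1)$ is the hypothesis. Let $n\ge1$, and assume $(a_m)$ for $m\le n$ and $(b_m)$ for $m<n$.

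For $i+j=n-1$, compute $\partial h_{ij}$ in two ways:
$$h_{i+1,j}-h_{i,j+1}=-\tfrac12[h_{ij},[U,V]]=h_{0n}-h_{n0}=:\zeta .$$
Thus $h_{k,n-k}=h_{n0}-(n-k)\zeta$ and $(n+1)\zeta=0$.

For $i+j<n$ the derivation $\ad h_{ij}$ depends only on $i+j$, since this holds on $U$ and $V$. So for $1\le k\le n$ the element $t_k=[h_{ij},U_k]$, with $i+j=n-k$, is well defined, and $t_n=2U_{n+1}$. As $[U_i,U_k]=0$, the Jacobi identity gives $[h_{ij},U_k]=[h_{kj},U_i]$. With $i=0$ this yields
$$t_k=[h_{k,n-k},U]=t_n-(n-k)[\zeta,U].$$
If $n\ge3$, the choice $i=1$, $k=2$ gives $t_2=t_1$, and so $[\zeta,U]=0$. If $n\le2$, then $\zeta=0$ because $p\ge5$. In both cases $(b_n)$ follows.

Finally put $c_i=[U_i,U_{n+1-i}]$. Applying $\partial$ to $(a_n)$ gives $c_{i+1}=-c_i$. Applying $\ad h_{10}$ to $[U_0,U_{n-1}]=0$ gives $c_2=-c_0$. So all $c_i$ vanish, which is $(a_{n+1})$.
\end{pf}

We also use the following theorem of Prasad and Raghunathan~\cite{PR}. If $D$ is the quaternion division algebra over a local field of characteristic $p\ge5$, then the continuous cohomology group $H^2(\SL_1(D),\mathbb{R}/\mathbb{Z})$ vanishes. Consequently, in any profinite central extension of $\SL_1(D)$, every continuous character of the kernel extends to the whole group.

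\medskip
\begin{pf}[Proof of Theorem~\ref{th:break}]
(b) Let $f=2m+1$. The field $\Fq(y)$ has break $1$, so we may assume $y\in K$. Apply Proposition~\ref{pr:rel} with $\eps<r/q=p^{-m}$. Any two indices in $\mathbb{Z}/f$ differ by at most $m$, so all the $E_i$ commute. Hence $G$ is abelian, and $K=\Fq(y)$.

(a) Let $f=2m$. Choose $\eps$ with $2/(r-1)\le\eps<3/r$ and $u(K)\le1+\eps$. Replace $K$ by the compositum of all admissible extensions with break at most $1+\eps$. Then $M\subseteq K$. We must show that the kernel $N$ of $\rho:G\to P$ is trivial.

By Proposition~\ref{pr:rel}, $E_i$ and $E_j$ commute unless $j=i+m$, and the pair $E_i,E_{i+m}$ satisfies the hypothesis of Lemma~\ref{le:lie}. Let $\lie_i$, $i\in\mathbb{Z}/m$, be the algebra generated by this pair. Then $\g\otimes\Fq=\sum_i\lie_i$.

The map $\rho$ induces a graded homomorphism $\rho_*:\g\otimes\Fq\to\mathfrak{gl}_2(\Fq[z])$. By (\ref{eq:first}) it sends $E_0$ to $ze_{12}$, $E_m$ to $ze_{21}$, and the other $E_i$ to $0$. So it kills $\lie_i$ for $i\ne0$. By Lemma~\ref{le:lie}, the part of $\lie_0$ of degree $2k+1$ is spanned by $U_k$ and $V_k$. These go to $z^{2k+1}e_{12}$ and $z^{2k+1}e_{21}$, so $\rho_*$ is injective there.

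Let $n$ be odd and let $v=\sum_iv_i\in\g_n$, with $v_i\in\lie_i$ of degree $n$. If $\rho_*(v)=0$, then $v_0=0$. The $p$-th power map of $\Fq$ acts on $\g\otimes\Fq$. It fixes $v$ and sends $E_i$ to $E_{i+1}$, so it permutes the $\lie_i$ cyclically. Hence all $v_i$ vanish. We conclude that
\begin{equation}\label{eq:even}
N\cap G_n=N\cap G_{n+1}\qquad\text{for odd } n .
\end{equation}

Let $\mu\subset\Fq^\times$ be the group of $(r+1)$-st roots of unity. For $\omega\in\mu$ put $d=\mathrm{diag}(\omega,\omega^{-1})$. The matrix $dYd^{-1}$ solves (\ref{eq:mod}) with $\omega^2x$ in place of $x$, and it has the same determinant as $Y$. Since $\Gal(M/\Fq(x))$ is all of $P$, there is an automorphism of $M$ with $x\mapsto\omega^2x$ and $Y\mapsto dYd^{-1}$. By maximality $K$ is Galois over $\Fq(x^{r+1})$. The order of $\mu$ is prime to $p$, so this action of $\mu$ lifts to $K$. It acts on $P=G/N$ through conjugation by the matrices $d$, which form a complement to $P$ in $\SL_1(D)$. We obtain an exact sequence
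$$1\to N\to G\rtimes\mu\to\SL_1(D)\to1 .$$

The element $\omega$ acts on $\g_1=\Fq$ as multiplication by $\omega^{\pm2}$. This has two consequences. First, $[G,\mu]$ maps onto $G/G_2$, so the conjugates of $\mu$ generate $G\rtimes\mu$ topologically. Second, $\mu$ acts on $E_i$ and $E_{i+m}$ by mutually inverse characters. By Lemma~\ref{le:lie} it then acts trivially on $\g_n$ for even $n$.

By (\ref{eq:even}), $\mu$ acts trivially on every layer $(N\cap G_n)/(N\cap G_{n+1})$. Its order is prime to $p$, so it centralizes $N$. As $N$ is normal, all conjugates of $\mu$ centralize $N$, and therefore $N$ is central.

By the theorem of Prasad and Raghunathan, every character of $N$ extends to $G\rtimes\mu$. This group is generated by the conjugates of $\mu$, so its characters have order dividing $r+1$. Since $N$ is an abelian pro-$p$ group, $N=1$.
\end{pf}

\section{Concluding remarks}\label{sec:con}

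For $p\ge5$ and $q=r^2$, Theorems~\ref{th:rigid} and~\ref{th:wild} place the threshold for modularity of extremal towers between $\frac23(r-1)$ and $\frac23r$. We have not determined its exact value, and the rigidity statement is open for $p=2$ and $p=3$.

Theorem~\ref{th:rigid} does not require the tower to be recursive. It does require Artin--Schreier steps and a single ramified place, so it does not settle Elkies' question for general towers. Likewise, our upper bound over non-square fields concerns extremal towers only and does not bound Ihara's constant. It would be interesting to know whether arbitrary towers show a similar gap below the Drinfeld--Vl\u{a}du\c{t} bound.

\end{document}
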